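\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\tO}{\widetilde O}
\newcommand{\tE}{\widetilde E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Optimality of spectral methods for community detection in dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral methods detect communities in the stochastic block model as soon as the signal-to-noise ratio $\tau$ exceeds the Kesten-Stigum (KS) threshold $\tau=1$. It is conjectured that no efficient algorithm does better, although exhaustive search does when there are many blocks. We derive this exact threshold for dense block models, by average-case reductions, from an assumption that involves no sharp constant. The assumption concerns mixtures of Gaussians in dimension $m$ with unknown common covariance, for which known efficient algorithms need at least about $m^{3/2}$ samples.

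For the block model with Gaussian weights, we show that a polynomial-time algorithm succeeding at any $\tau<1$ would detect such mixtures from any superlinear number of samples. For graphs of density $1/2$, the same holds when $\tau<2/\pi$.

We then reach the threshold itself for graphs. An algorithm that succeeds at any $\tau<1$, and tolerates a polynomially small fraction of adversarial changes, would detect such mixtures from $m^{1.4}$ samples. Unless this is possible, the KS threshold is exactly the threshold for efficient robust detection, for any number of blocks.
\end{abstract}

\section{Introduction}

\subsection{Background}

In the stochastic block model (SBM), every vertex has a hidden type, and the probability of an edge depends on the types of its endpoints. Decelle et al.\ \cite{DKMZ} predicted that the types can be estimated in polynomial time exactly when a signal-to-noise ratio $\tau$ is larger than $1$, the Kesten-Stigum threshold. They also predicted that with enough blocks, exponential-time algorithms succeed below it.

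The algorithmic half of this picture is now well understood \cite{BLM,AS}, even under adversarial perturbations. Stephan and Massouli\'e \cite{SM} gave a spectral method that reaches the threshold when $n^\varepsilon$ vertices are perturbed. Later algorithms tolerate a constant fraction of corruptions \cite{BMR,DdNS,DdHS,MRW}. With two blocks, this is possible with optimal accuracy and in nearly linear time \cite{HHMRS}. With many blocks, all these methods are optimal only insofar as the KS threshold is.

The evidence for this is of two kinds. The first consists of lower bounds against restricted algorithms, such as low-degree polynomials \cite{HS} and certain semidefinite programs \cite{BMR}. These locate the threshold exactly. Extending them to all algorithms requires the low-degree conjecture \cite{DHSS}, one form of which is false \cite{BHJK}. The second kind consists of reductions from another problem, usually planted clique \cite{BR,HWX,BBH}; see also \cite{BH} for a reduction between spiked matrix models. Reductions apply to all algorithms, but these ones lose constant or logarithmic factors in the signal. They cannot tell $\tau=0.01$ from $\tau=0.99$.

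We give reductions that reach every $\tau<1$. Our starting point is an idea of Bandeira, Kunisky and Wein \cite{BKW}. They take a random subspace that contains a hidden vector, and make it the top eigenspace of a Gaussian matrix. This gives hardness of certification, but the resulting matrix is far from a block model. We show how to place the subspace so that the output does have the law of a block model.

\subsection{Summary of main results}

Fix $r\ge2$ and a positive probability vector $\pi$ on $[r]$, and let $k=r-1$. Choose $\phi(1),\dots,\phi(r)\in\R^k$ with
\[ \langle\phi(i),\phi(j)\rangle=\one_{i=j}/\pi_i-1 .\]
Under $\pi$, the vector $\phi$ has mean zero and identity covariance.

\begin{definition}
Let $\lambda\ne0$, and draw the types $\sigma_1,\dots,\sigma_n$ independently from $\pi$.
\begin{enumerate}
\item In the \emph{dense SBM}, each pair $uv$ is an edge independently with probability
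\[ \frac12\Big(1+\frac{\lambda}{\sqrt n}\langle\phi(\sigma_u),\phi(\sigma_v)\rangle\Big). \]
\item In the \emph{weighted SBM}, one observes $Y_{uv}=\frac\lambda n\langle\phi(\sigma_u),\phi(\sigma_v)\rangle+W_{uv}$. Here $W$ is a GOE matrix, with density proportional to $\exp(-\frac n4\tr W^2)$.
\end{enumerate}
The signal-to-noise ratio is $\tau=\lambda^2$. The \emph{null model} is obtained by setting $\lambda=0$.
\end{definition}

For uniform $\pi$ this is the usual symmetric model, assortative or disassortative. In both versions an eigenvalue leaves the bulk of the centered matrix exactly when $\tau>1$.

\begin{definition}
An algorithm achieves \emph{detection} if it tells the model from the null model with both error probabilities tending to $0$. It achieves \emph{partial reconstruction} if, for some $c>0$, its output $\hat\sigma$ satisfies with high probability
\[ \max_{s\in\mathfrak S_r}\frac1n\sum_u\one_{\hat\sigma_u=s(\sigma_u)}\ \ge\ \max_i\pi_i+c .\]
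\end{definition}

Our reductions start from the following problem, an instance of non-Gaussian component analysis.

\begin{definition}\label{def:mixture}
In the \emph{mixture problem} one observes $N$ samples in $\R^m$, with $m=m(N)>k$. Under the null hypothesis they are independent standard Gaussian vectors. Under the alternative, they are
\[ a_u=O\big(\sqrt{1-\eta^2}\,\phi(\sigma_u)+\eta g_u,\ g'_u\big),\qquad \eta=1/N, \]
where $O$ is a hidden uniform orthogonal matrix, and $\sigma_u\sim\pi$, $g_u\sim\mathcal N(0,I_k)$, $g'_u\sim\mathcal N(0,I_{m-k})$ are independent. The problem is \emph{hard in dimension $m(N)$} if no randomized polynomial-time algorithm achieves detection.
\end{definition}

The alternative is a mixture of $r$ well-separated Gaussians with a common covariance, whose first two moments agree with the null. It is believed to be hard in dimension $N^a$ for every $a>2/3$; we review the evidence below. Our first result needs much less.

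\begin{theorem}\label{thm:weighted}
Assume that the mixture problem is hard in some dimension $m(N)=o(N)$. Then for every $\tau<1$, no polynomial-time algorithm achieves detection or partial reconstruction in the weighted SBM. The same holds in the dense SBM for every $\tau<2/\pi$.
\end{theorem}

The factor $2/\pi$ is the price of replacing a Gaussian weight by its sign. A second reduction removes it for robust algorithms.

\begin{definition}
An \emph{edge adversary} of strength $\gamma$ sees the graph and the types, and adds or removes at most $\gamma$ edges. A \emph{vertex adversary} of strength $\gamma$ chooses $\gamma$ vertices and alters any edges incident to them. An algorithm \emph{tolerates} one of these adversaries if it succeeds whatever that adversary does. For detection, the adversary acts under both hypotheses.
\end{definition}

Changing $O(n^{3/2})$ edges suffices to erase the communities, so the natural scales are $n^{3/2}$ edges and $n$ vertices.

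\begin{theorem}\label{thm:graph}
Assume that the mixture problem is hard in dimension $\lfloor N^a\rfloor$ for some $a\in[1/2,3/4)$. Let $\tau<1$ and $\varepsilon>0$. Then no polynomial-time algorithm achieves detection or partial reconstruction in the dense SBM while tolerating the edge adversary of strength $n^{2a+\varepsilon}$. The same holds for the vertex adversary of strength $n^{2a-1/2+\varepsilon}$.

Conversely, for $\tau>1$, a polynomial-time algorithm achieves detection while tolerating the edge adversary of strength $\Omega(n^{3/2})$.
\end{theorem}

For instance, $a=5/7$ corresponds to $N=m^{1.4}$ samples, and rules out tolerance to $n^{1.43}$ edges or to $n^{0.93}$ vertices. To our knowledge, these are the first reductions that reach the exact threshold in the symmetric model. We make three comments on their scope.
\begin{enumerate}
\item The barrier is computational. For uniform $\pi$, maximizing the correlation with the data over all nearly balanced labelings achieves detection when $\tau>4\log r/(r-1)$, by a union bound as in \cite{BMVVX}. This value is below $1$ for $r\geq11$, and the test tolerates $o(n^{3/2})$ edge changes.
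\item The assumptions hold with polynomial room to spare according to current evidence, and the constant $1$ does not appear in them. It is produced by the reductions.
\item We do not treat graphs of bounded degree, the setting of \cite{DKMZ,SM}. For dense graphs with $2/\pi\le\tau<1$, we do not rule out non-robust algorithms. Both questions remain open.
\end{enumerate}

\subsection{Detailed setting and results}

\subsubsection*{The mixture problem}

With a linear number of samples, the hidden subspace can be found by exhaustive search. Known efficient methods use the first moment tensor that differs from the Gaussian one. If its order is $j\ge3$, they need about $m^{j/2}$ samples. Polynomial gaps of this kind are supported by lower bounds for statistical queries \cite{DKS}, low-degree polynomials \cite{DDW,MW,DH} and sum-of-squares proofs \cite{DKPP}, mostly stated for one hidden direction. The noise $\eta$ cannot be dropped, since lattice methods succeed when it is exponentially small \cite{ZSWB,DK}.

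Stack $n$ samples as the rows of a matrix $X\in\R^{n\times m}$. Up to a rotation on the right,
\begin{equation}\label{eq:input}
X=(x,Z),\qquad x\in\R^{n\times k},\quad Z\in\R^{n\times m'},\quad m'=m-k,
\end{equation}
where $Z$ has independent standard Gaussian entries. The null hypothesis is the case $k=0$. Our reductions use only the column span of $X$ and the matrix $XX^\top$, so the rotation plays no role.

The next two theorems are unconditional, and hold for deterministic $x$. We take $0<\lambda<1$. Negative $\lambda$ is handled by negating the output. As usual, we allow real arithmetic and Gaussian sampling.

\subsubsection*{The weighted model}

Let $P_x$ be the law of $\frac\lambda nxx^\top+W$, and $Q$ the law of $W$. Fix $b$ with $2<b<\lambda+1/\lambda$, and set
\[ c=\lambda+\frac{1-m/n}{\lambda}. \]

\begin{algo}\label{alg:weighted}
Let $V$ be the column span of $X$.
\begin{enumerate}
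\item Sample $W$ from $Q$ conditioned on $\|W\|\le b$, and a standard Gaussian matrix $\Gamma\in\R^{n\times m}$.
\item Let $V_0$ be the column span of $(cI-W)^{-1/2}\Gamma$.
\item Sample a uniform orthogonal matrix $U$ such that $UV_0=V$, and output $Y=UWU^\top$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:contiguity}
Let $m=o(n)$, and let $\widehat P_x$ be the law of the output on input \eqref{eq:input}. If $k=0$, it is within total variation distance $o(1)$ of $Q$. If $k\geq1$, then for every $C_0$ there are $C,\beta>0$ such that
\[ \E_{\widehat P_x}f\le C\,(\E_{P_x}f)^\beta+o(1), \]
uniformly over $[0,1]$-valued functions $f$ and over $x$ with $\|x^\top x/n-I\|\le C_0/\sqrt n$.
\end{theorem}

Nothing else is assumed about $x$. In particular, the same algorithm reduces the problem of a planted sparse vector in a random subspace \cite{MW} to sparse PCA in the spiked Wigner model, at any signal strength below the spectral threshold.

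\subsubsection*{Graphs}

We encode a graph by a symmetric matrix $B$ with zero diagonal, with entries $+1$ on edges and $-1$ on non-edges. Put $\mu=\lambda/\sqrt n$. Let $\mathbb G_x$ be the law under which the $B_{uv}$ are independent with means $\mu\langle x_u,x_v\rangle$, where $x_u$ is the $u$-th row of $x$.

A first attempt is to give $B_{uv}$ the mean $\mu(XX^\top)_{uv}$. This plants $x$, but it also plants the $m'$ columns of $Z$, which together are easily detected. We reveal the edges one at a time, and subtract from each mean a prediction of the contribution of $Z$. This is the innovations idea from filtering theory \cite{Kai}.

Let $\chi:\R\to[-1/2,1/2]$ be smooth with bounded derivative, and such that $\chi(s)=s$ for $|s|\le1/4$. Set $\kappa=\sqrt m\log^2n$ and $c_0=(1-\lambda)^2/2$.

\begin{algo}\label{alg:graph}
Let $K=XX^\top$, and start from the $n\times n$ matrix $A=0$. Visit the pairs of vertices in uniformly random order. When $i$ pairs have been visited, put $t=i/\binom n2$ and treat the next pair $uv$ as follows.
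\begin{enumerate}
\item Let $\Sigma=((1+\tau t)I-A)^{-1}$ if $A\preceq(1+\tau t-c_0)I$, and $\Sigma=0$ otherwise.
\item Let $o_{uv}$ be the point of $[-\kappa,\kappa]$ closest to $m\Sigma_{uv}$.
\item Draw $B_{uv}\in\{\pm1\}$ with mean $\chi(\mu(K_{uv}-o_{uv}))$.
\item Set $A_{uv}=A_{vu}=\mu B_{uv}+\mu^2o_{uv}$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:entropy}
Let $\sqrt n\le m\le n^{3/4}$ and $k\geq0$. Assume that $\max_u\|x_u\|=O(1)$ and $\|x^\top x\|\le(1+o(1))n$. The law $\widehat{\mathbb G}_x$ of $B$ on input \eqref{eq:input} satisfies
\[ \KL(\widehat{\mathbb G}_x\,\|\,\mathbb G_x)=\tO(m^4/n^2). \]
\end{theorem}

\subsection{Notations and outline of the paper}

For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms, and $\circ$ is the entrywise product. For a symmetric matrix $M$ and a subspace $V$, we write $M_V$ for the compression of $M$ to $V$. The notation $\tO$ hides powers of $\log n$. Constants may depend on $\pi$ and $\lambda$. An event has \emph{overwhelming probability} if it fails with probability $n^{-\omega(1)}$.

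Section~\ref{sec:weighted} proves Theorem~\ref{thm:contiguity} and Section~\ref{sec:graph} proves Theorem~\ref{thm:entropy}. Section~\ref{sec:hardness} deduces the hardness results. The appendices contain two technical estimates and the converse part of Theorem~\ref{thm:graph}.

\section{Reduction to the weighted model}\label{sec:weighted}

\subsection{Two results on random matrices and subspaces}

We use the following form of the eigenvalue transition for deformed Wigner matrices.

\begin{theorem}[\cite{PRS}]\label{thm:bbp}
Let $W$ be a GOE matrix, or a symmetric matrix with zero diagonal whose entries $\sqrt nW_{uv}$, $u<v$, are i.i.d.\ from a fixed bounded law with mean $0$ and variance $1$. Let $D_n\succeq0$ be deterministic matrices of bounded rank with $\|D_n\|\to\theta$. Then $\lambda_{\max}(W+D_n)$ converges in probability to $2$ if $\theta\le1$, and to $\theta+1/\theta$ otherwise.
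\end{theorem}

We also need the density of a linear image of a uniform subspace.

\begin{theorem}[\cite{Chi}]\label{thm:macg}
Let $\Omega\succ0$ be an $n\times n$ matrix, and $F$ a uniform $m$-dimensional subspace of $\R^n$. With respect to the uniform law, $\Omega^{-1/2}F$ has density
\[ V\mapsto(\det\Omega)^{m/2}(\det\Omega_V)^{-n/2}. \]
\end{theorem}

\subsection{The law of the output}

Write $Q_b$ for the law $Q$ conditioned on $\|W\|\le b$. In Algorithm~\ref{alg:weighted}, the pair $(W,V_0)$ is invariant under rotations, so $V_0$ is uniform. The output has the conditional law of $W$ given $V_0=V$. By Theorem~\ref{thm:macg}, given $V$, the density of $Y$ with respect to $Q_b$ is
\begin{equation}\label{eq:kernel}
(\det\Omega)^{m/2}(\det\Omega_V)^{-n/2},\qquad\Omega=cI-Y .
\end{equation}
If $k=0$, then $V$ is uniform and $Y$ has law $Q_b$. This proves the first claim of Theorem~\ref{thm:contiguity}.

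Now let $k\geq1$, and let $L$ be the column span of $x$. The key step is that the random part of $V$ can be integrated out exactly.

\begin{lemma}\label{lem:exact}
Let $\Omega'$ be the Schur complement of $\Omega_L$ in $\Omega$, an operator on $L^\perp$. Then
\[ \frac{d\widehat P_x}{dQ_b}(Y)=(\det\Omega_L)^{-(n-m)/2}\,g(\Omega'),\qquad g(\Omega')=\E\big[(\det\Omega'_{F'})^{k/2}\big], \]
where $F'$ is a uniform subspace of $L^\perp$ of dimension $n-m$.
\end{lemma}

\begin{proof}
We have $V=L\oplus V'$, where $V'$ is a uniform subspace of $L^\perp$ of dimension $m-k$. Schur's formula gives $\det\Omega=\det\Omega_L\det\Omega'$ and $\det\Omega_V=\det\Omega_L\det\Omega'_{V'}$. So \eqref{eq:kernel} equals
\[ (\det\Omega_L)^{-\frac{n-m}2}\cdot\Big[(\det\Omega')^{\frac{m-k}2}(\det\Omega'_{V'})^{-\frac{n-k}2}\Big]\cdot\Big(\frac{\det\Omega'}{\det\Omega'_{V'}}\Big)^{k/2}. \]
By Theorem~\ref{thm:macg} in $L^\perp$, the bracket is the density of $V'=\Omega'^{-1/2}F$, with $F$ uniform of dimension $m-k$. For this subspace, $\det\Omega'_{V'}=1/\det(\Omega'^{-1})_F$. Jacobi's identity for complementary minors reads $\det\Omega'\det(\Omega'^{-1})_F=\det\Omega'_{F'}$, where $F'$ is the orthogonal complement of $F$ in $L^\perp$. Averaging over $F$ gives the result.
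\end{proof}

The first factor depends only on the $k\times k$ block $Y_L$, as does $dP_x/dQ$. In the second factor the exponent $k/2$ is bounded, however large $m$ is. This factor therefore has fluctuations of constant order.

\subsection{Proof of Theorem~\ref{thm:contiguity}}

Write $Y_L=\lambda I+H/\sqrt n$. For a small constant $\delta>0$, let
\[ \mathcal G=\{\|Y\|\le b,\ \|H\|\le\delta\sqrt n\}. \]
Under $P_x$, the block $H$ is independent of $Y_{L^\perp}$, and has density proportional to $\exp(-\frac14\|H-H_0\|_F^2)$ for some $H_0=O(1)$. By Theorem~\ref{thm:bbp}, $P_x(\mathcal G)\to1$.

We next check that $\widehat P_x(\mathcal G)\to1$. By the semicircle law,
\begin{equation}\label{eq:stieltjes}
\frac1n\tr(cI-W)^{-1}=\frac{c-\sqrt{c^2-4}}2+o(1)=\min(\lambda,1/\lambda)+o(1)=\lambda+o(1).
\end{equation}
The last equality is where the KS threshold appears. Since $m=o(n)$, concentration of Gaussian quadratic forms and a net of the unit sphere of $\R^m$ give, in operator norm,
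\[ \Gamma^\top\Gamma/n=I+o(1),\qquad\Gamma^\top(cI-W)^{-1}\Gamma/n=\lambda I+o(1) \]
with high probability. Hence $(cI-W)_{V_0}=\lambda^{-1}I+o(1)$, that is, $Y_V=\lambda I+o(1)$. As $L\subset V$, the claim follows.

We now compare the densities on $\mathcal G$. Choose $\lambda<\lambda'<1$. Since $c-\lambda=(n-m)/(n\lambda)$, a Taylor expansion shows that for $\delta$ small and $n$ large,
\[ -\frac{n-m}2\log\det\Omega_L=\mathrm{const}+\frac{\lambda\sqrt n}2\tr H+\zeta_1,\qquad|\zeta_1|\le\frac{\lambda'^2}4\|H\|_F^2 .\]
On the other hand,
\[ \log\frac{dP_x}{dQ}=\mathrm{const}+\frac{\lambda\sqrt n}2\tr H+O(\|H\|_F), \]
so the terms of order $\sqrt n$ cancel.

On matrices with spectrum in $[c-b,c+b]$, the function $\log\det$ of any compression is $O(1)$-Lipschitz for the trace norm. So is $\log g$. On $\mathcal G$, both $\Omega'$ and $cI-Y_{L^\perp}$ are such matrices, and their difference has rank at most $k$. Thus $\log g(\Omega')=\psi(Y_{L^\perp})+O(1)$, where $\psi$ is an extension of $\log g(cI-\cdot)$ from the ball $\{\|\cdot\|\le b\}$ that is $O(\sqrt n)$-Lipschitz for the Frobenius norm. The entries of $Y_{L^\perp}$ have variance $O(1/n)$. By Gaussian concentration, $\psi-\E\psi$ is sub-Gaussian under $P_x$, with a bounded parameter.

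Altogether, on $\mathcal G$ we have $d\widehat P_x/dP_x=c_ne^\zeta$, with $c_n$ deterministic and
\[ |\zeta|\le\frac{\lambda'^2}4\|H\|_F^2+C\|H\|_F+|\psi-\E\psi|+C. \]
The right-hand side is tight under $P_x$, and $\widehat P_x(\mathcal G)\le1$, so $c_n=O(1)$. Because $\lambda'<1$, the variable $e^\zeta\one_{\mathcal G}$ is bounded in $L^p(P_x)$ for some $p>1$. H\"older's inequality gives $\E_{\widehat P_x}[f\one_{\mathcal G}]\le C(\E_{P_x}f)^{1-1/p}$. \qed

\section{Reduction to graphs}\label{sec:graph}

\subsection{Strategy of proof}

Rotations are no longer available. Instead we follow the conditional law of $Z$ while Algorithm~\ref{alg:graph} runs. Call \emph{history} at step $i$ the list of the first $i$ pairs and their signs, and let $\E_i$ be the expectation given the history. The matrices $A$ and $\Sigma$, and the past offsets $o_{uv}$, are functions of the history. Put
\[ K'=ZZ^\top,\qquad M=\E_i[K'],\qquad\rho=m/\sqrt n\ge1 .\]
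Given the history, the next sign has mean close to $\mu(\langle x_u,x_v\rangle+M_{uv}-o_{uv})$. We must therefore show that $m\Sigma$ predicts $M$ well.

\begin{proposition}\label{prop:filter}
Uniformly in $i$, with overwhelming probability,
\[ \|M-m\Sigma\|_F=\tO(m\rho). \]
\end{proposition}

The proof uses integration by parts. Given the history, the density of $Z$ is proportional to
\[ e^{-\|Z\|_F^2/2}\prod_{uv\text{ visited}}\big(1+B_{uv}\,\chi(\mu(K_{uv}-o_{uv}))\big). \]
Let $R$ be the symmetric matrix whose entry at a visited pair is the logarithmic derivative of the corresponding factor with respect to $K_{uv}$, with zeros elsewhere. Then $S=(I-R)Z$ is minus the gradient of the log-density. For every polynomial map $F:\R^{n\times m'}\to\R^{n\times m'}$ with coefficients depending on the history, Stein's identity gives
\begin{equation}\label{eq:stein}
\E_i\langle F(Z),S\rangle=\E_i\operatorname{div}F(Z).
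\end{equation}
In particular $\E_i[SZ^\top]=m'I$. The matrix $\Sigma$ is chosen so that $S\approx\Sigma^{-1}Z$, which suggests that $M\approx m\Sigma$.

One application of \eqref{eq:stein} only gives an error $\tO(m^{3/2})$. This is useful only for $m\ll n^{2/3}$, where the mixture problem can be easy. Two further applications gain the missing factor. They are carried out in Appendix~\ref{app:filter}.

\subsection{Typical bounds}

Let $E$ be the $0$--$1$ symmetric matrix of the visited pairs, and $\tE=E-t(\one\one^\top-I)$ its centered version. Let $d\in\R^n$ be the diagonal of $K'$. Define $R'$ by
\begin{equation}\label{eq:score}
R=A-\mu^2E\circ K+R' .
\end{equation}

\begin{lemma}\label{lem:good}
Uniformly in $i$, the following hold with overwhelming probability.
\begin{enumerate}
\item $\|Z^\top Z-nI\|=O(\sqrt{nm})$ and $\max_{u\ne v}|K'_{uv}|\le\kappa/2$. Moreover $\max_u|d_u-m'|=\tO(\sqrt m)$ and $|\sum_ud_u-nm'|=\tO(\sqrt{nm})$.
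\item $\|\tE\|$ and $\|\tE\one\|_\infty$ are $\tO(\sqrt n)$. Moreover $\|\tE d\|_\infty=\tO(m\sqrt n)$, $\|\tE\circ K'\|=\tO(\sqrt{nm})$ and $\|(E\circ xx^\top)Z\|_F=\tO(n\sqrt m)$.
\item $\|R'\|=\tO(m/n)$.
\item $A\preceq(1+\tau t-c_0)I$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:good}. The condition $\tau<1$ is used only in (iv).

We need these bounds under $\E_i$. Let $\mathcal G$ be the event of the lemma and $p$ a large constant. Call a history \emph{typical} if
\[ \E_i\big[(1+\|Z\|_F)^p\,\one_{\mathcal G^c}\big]\le n^{-p}. \]
By the Cauchy-Schwarz and Markov inequalities, the history is typical with overwhelming probability. A typical history satisfies (iv), since (iv) is determined by the history. Every quantity that we integrate is bounded by a fixed polynomial in $n$ and $\|Z\|_F$. For a typical history, we may thus use Lemma~\ref{lem:good} inside $\E_i$ at the cost of additive errors $O(n^{-10})$. We omit these errors.

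\subsection{Proof of Theorem~\ref{thm:entropy}}

Consider a typical history that satisfies Proposition~\ref{prop:filter}. On $\mathcal G$, the argument of $\chi$ is $\tO(\sqrt{m/n})=o(1)$, so $\chi$ acts as the identity. Given the history and the next pair $uv$, the mean of $B_{uv}$ is then
\[ \mu\langle x_u,x_v\rangle+\mu(M_{uv}-o_{uv}). \]
Since $|M_{uv}|\le\kappa$, the truncation in step (ii) of the algorithm can only help: $|M_{uv}-o_{uv}|\le|M_{uv}-m\Sigma_{uv}|$.

The relative entropy of a sign of mean $s$ with respect to a sign of mean $s'$ is at most $(s-s')^2/(1-s'^2)$. The next pair is uniform among the $\binom n2-i$ remaining ones, independently of $Z$. The other histories contribute $n^{-\omega(1)}$ in total. By convexity and the chain rule,
\[ \KL(\widehat{\mathbb G}_x\,\|\,\mathbb G_x)\le\sum_{0\le i<\binom n2}\frac{\mu^2\,\tO(m^2\rho^2)}{\binom n2-i}+o(1)=\tO(m^4/n^2). \]
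This proves the theorem. \qed

\section{From the reductions to hardness}\label{sec:hardness}

Given $N$ samples, we apply the reductions to the first $n=\lfloor N/2\rfloor$. Under the alternative, $x$ has rows $\sqrt{1-\eta^2}\phi(\sigma_u)+\eta g_u$. These rows are bounded with high probability, and $\sqrt n\,\|x^\top x/n-I\|$ is tight. Let $x^0$ be the matrix with rows $\phi(\sigma_u)$, so that $P_{x^0}$ and $\mathbb G_{x^0}$ are the two block models given $\sigma$. With high probability, $\KL(P_x\|P_{x^0})$ and $\KL(\mathbb G_x\|\mathbb G_{x^0})$ are $\tO(n\eta^2)=o(1)$. We may therefore replace $x$ by $x^0$ in the target laws.

\begin{lemma}\label{lem:holdout}
If a polynomial-time algorithm achieves partial reconstruction of $\sigma_1,\dots,\sigma_n$ from the first $n$ samples, and $m\le n$, then the mixture problem is not hard.
\end{lemma}

\begin{proof}
Let $y_j$ be the indicator vector of $\{u:\hat\sigma_u=j\}$, and $v_j$ the normalization of $X^\top y_j$ when this vector is nonzero. Project the remaining samples on each $v_j$. Reject the null if one of the empirical distribution functions is at uniform distance more than $N^{-1/4}$ from the standard Gaussian one. Under the null, this has probability $o(1)$.

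Suppose that the alternative holds and that $\hat\sigma$ succeeds. For any permutation $s$, we have $\sum_i\pi_i\|y_{s(i)}\|^2\le n\max_i\pi_i$. So for some $i$ and $j$,
\[ \frac{cn}r\le\sum_uy_j(u)(\one_{\sigma_u=i}-\pi_i)=\pi_i\langle\phi(i),x^{0\top}y_j\rangle. \]
Thus $\|x^\top y_j\|=\Omega(n)$, while $\|X^\top y_j\|=O(n)$. The component $w$ of $v_j$ in the hidden subspace has norm bounded away from $0$.

Along any subsequence on which $w$ converges, the projection of a fresh sample converges in law to $\langle w,\phi\rangle+\sqrt{1-\|w\|^2}\,g$, with $g$ an independent standard Gaussian. This law is not standard Gaussian. Otherwise, by comparing characteristic functions, the finitely valued variable $\langle w,\phi\rangle$ would be a nondegenerate Gaussian. The test therefore rejects with high probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Run a supposed algorithm for the weighted SBM on the output of Algorithm~\ref{alg:weighted}. Apply Theorem~\ref{thm:contiguity}, with $f$ the probability of failure given $(\sigma,Y)$. The algorithm still succeeds with high probability, and a detection algorithm also succeeds under the null. This solves the mixture problem, directly or through Lemma~\ref{lem:holdout}.

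For the dense SBM with $\tau<2/\pi$, take the signs of the off-diagonal entries of the weighted SBM with parameter $\lambda\sqrt{\pi/2}$. They are independent given $\sigma$, with means $\mu\langle\phi(\sigma_u),\phi(\sigma_v)\rangle+O(n^{-3/2})$. Their relative entropy with respect to the dense SBM is $O(1/n)$, and the null model is mapped to the null model. So the second claim follows from the first.
\end{proof}

\begin{proof}[Proof of the hardness part of Theorem~\ref{thm:graph}]
We use Marton's inequality \cite{Mar}. If $\mathbb Q$ is a product measure with $\ell$ coordinates, any law $\mathbb P$ can be coupled with $\mathbb Q$ so that the expected number of differing coordinates is at most $\sqrt{\ell\,\KL(\mathbb P\|\mathbb Q)/2}$.

First take the pairs of vertices as the coordinates of $\mathbb G_x$. By Theorem~\ref{thm:entropy}, we get a coupling with $\widehat{\mathbb G}_x$ in which $\tO(m^2)=\tO(n^{2a})$ edges differ on average. Next take the $n$ rows $(B_{uv})_{v<u}$ as coordinates. We get a coupling in which $\tO(m^2/\sqrt n)=\tO(n^{2a-1/2})$ rows differ on average, and every differing edge is incident to the vertex of such a row.

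In both cases, the adversary samples the coupled graph, and does nothing if it exceeds the budget. By Markov's inequality the latter has probability $o(1)$. The output of Algorithm~\ref{alg:graph}, jointly with $\sigma$, is thus within total variation distance $o(1)$ of an admissible perturbation of the dense SBM. The same holds for the null model, by the case $k=0$. An algorithm that tolerates the adversary succeeds on this output, and we conclude as before.
\end{proof}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{AS} E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.}, 2018.
\bibitem{BKW} A. Bandeira, D. Kunisky, A. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS 2020.
\bibitem{BMR} J. Banks, S. Mohanty, P. Raghavendra. Local statistics, semidefinite programming, and community detection. SODA 2021.
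\bibitem{BMVVX} J. Banks, C. Moore, R. Vershynin, N. Verzelen, J. Xu. Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. \emph{IEEE Trans. Inform. Theory}, 2018.
\bibitem{BR} Q. Berthet, P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT 2013.
\bibitem{BLM} C. Bordenave, M. Lelarge, L. Massouli\'e. Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs. FOCS 2015.
\bibitem{BBH} M. Brennan, G. Bresler, W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT 2018.
\bibitem{BH} G. Bresler, A. Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram-Schmidt perturbation. 2025.
\bibitem{BHJK} R. Buhai, J.-T. Hsieh, A. Jain, P. Kothari. The quasi-polynomial low-degree conjecture is false. 2025.
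\bibitem{Chi} Y. Chikuse. The matrix angular central Gaussian distribution. \emph{J. Multivariate Anal.}, 1990.
\bibitem{DDW} D. Davis, M. D\'iaz, K. Wang. Clustering a mixture of Gaussians with unknown covariance. 2021.
\bibitem{DKMZ} A. Decelle, F. Krzakala, C. Moore, L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E}, 2011.
\bibitem{DK} I. Diakonikolas, D. Kane. Non-Gaussian component analysis via lattice basis reduction. COLT 2022.
\bibitem{DKS} I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
\bibitem{DKPP} I. Diakonikolas, S. Karmalkar, S. Pang, A. Potechin. Sum-of-squares lower bounds for non-Gaussian component analysis. FOCS 2024.
\bibitem{DdHS} J. Ding, T. d'Orsi, Y. Hua, D. Steurer. Reaching Kesten-Stigum threshold in the stochastic block model under node corruptions. arXiv:2305.10227.
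\bibitem{DdNS} J. Ding, T. d'Orsi, R. Nasser, D. Steurer. Robust recovery for stochastic block models. arXiv:2111.08568.
\bibitem{DHSS} J. Ding, Y. Hua, L. Slot, D. Steurer. Low degree conjecture implies sharp computational thresholds in stochastic block model. 2025.
\bibitem{DH} R. Dudeja, D. Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann. Statist.}, 2024.
\bibitem{HHMRS} S. Hopkins, Y. Hua, S. Mohanty, A. Rajaraman, D. Steurer. Optimal robust community detection. arXiv:2611.25157.
\bibitem{HS} S. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. FOCS 2017.
\bibitem{HWX} B. Hajek, Y. Wu, J. Xu. Computational lower bounds for community detection on random graphs. COLT 2015.
\bibitem{Kai} T. Kailath. An innovations approach to least-squares estimation, Part I. \emph{IEEE Trans. Automat. Control}, 1968.
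\bibitem{MW} C. Mao, A. Wein. Optimal spectral recovery of a planted vector in a subspace. 2021.
\bibitem{Mar} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory}, 1986.
\bibitem{MRW} S. Mohanty, P. Raghavendra, D. Wu. Robust recovery for stochastic block models, simplified and generalized. arXiv:2402.13921.
\bibitem{MS} A. Montanari, S. Sen. Semidefinite programs on sparse random graphs and their application to community detection. STOC 2016.
\bibitem{PRS} A. Pizzo, D. Renfrew, A. Soshnikov. On finite rank deformations of Wigner matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2013.
\bibitem{SM} L. Stephan, L. Massouli\'e. Robustness of spectral methods for community detection. COLT 2019.
\bibitem{Tal} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES}, 1995.
\bibitem{Tro} J. Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.}, 2011.
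\bibitem{ZSWB} I. Zadik, M. J. Song, A. Wein, J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. COLT 2022.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:good}}\label{app:good}

We use two concentration inequalities.
\begin{itemize}
\item Suppose that the entries of a symmetric $n\times n$ matrix, in some order, are martingale differences bounded by $h$, with conditional variances at most $v$. By the matrix Freedman inequality \cite{Tro}, its norm is $\tO(\sqrt{nv}+h)$ with overwhelming probability.
\item Let $T$ be symmetric with independent entries of size $O(n^{-1/2})$, and let $D$ be deterministic. By Talagrand's inequality for convex functions \cite{Tal}, $\lambda_{\max}(T+D)$ deviates from its mean by more than $\delta$ with probability $O(e^{-\Omega(\delta^2n)})$.
\end{itemize}

\paragraph{Items (i) and (ii).} Item (i) consists of standard Gaussian estimates. These also give $\|x^\top Z\|=O(\sqrt{nm})$, hence $\|K\|\le(1+o(1))n$.

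Generate the order of the pairs from i.i.d.\ uniform times in $[0,1]$, and let $E^*$ be the indicator matrix of the pairs with time at most $t$. Its entries are i.i.d.\ Bernoulli$(t)$. With overwhelming probability the $i$-th smallest time is $t+\tO(1/n)$, and each row of $E-E^*$ has $\tO(1)$ nonzero entries. For the first four bounds in (ii), we may therefore replace $E$ by $E^*$. They then follow from the Freedman and Hoeffding inequalities, conditionally on $Z$. In the same way, $\|\tE\circ xx^\top\|=\tO(\sqrt n)$. The last bound holds because $E\circ xx^\top$ is independent of $Z$ and has Frobenius norm $O(n)$.

\paragraph{Item (iii).} Condition on the order, and on a matrix $X$ that satisfies (i). For a visited pair $e$, put
\[ s_e=\mu(K_e-o_e)=\tO(\sqrt{m/n}),\qquad\xi_e=B_e-s_e, \]
and put $\xi_e=0$ on the other pairs. The $\xi_e$ are martingale differences. Since $B_e^2=1$,
\[ R_e=\frac{\mu B_e}{1+B_es_e}=\frac{\mu\xi_e}{1-s_e^2},\qquad\mu\xi_e=A_e-\mu^2K_e .\]
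Hence $R'_e=\mu\xi_es_e^2/(1-s_e^2)$. These are martingale differences of size $\tO(mn^{-3/2})$, which gives (iii).

\paragraph{Item (iv).} Realize the signs as $B_e=\operatorname{sign}(s_e-U_e)$, with $U_e$ i.i.d.\ uniform on $[-1,1]$. The signs $B_e^0=\operatorname{sign}(-U_e)$ are i.i.d.\ and independent of $X$ and of the order. On visited pairs, the $\xi_e-B_e^0$ are bounded martingale differences with conditional variance at most $2|s_e|$. So $\mu\|\xi-E\circ B^0\|=o(1)$.

By the bounds above, $\mu^2\|E\circ K-tK\|=o(1)$. Let $\Pi$ be the projection on the column span $V$ of $X$, and let $T_t=\mu E^*\circ B^0$. Then
\[ A=\mu\xi+\mu^2E\circ K\preceq T_t+\tau t\,\Pi+o(1)I .\]

Fix $\delta>0$. For fixed $t\in(0,1]$ and any deterministic unit vectors $v$, Theorem~\ref{thm:bbp} with $\theta=\sqrt{\tau t}<1$ gives $\lambda_{\max}(T_t+\tau t\,vv^\top)\to2\sqrt{\tau t}$. The mean of this eigenvalue is nondecreasing in $t$, by Jensen's inequality. Using a finite grid of values of $t$, we see that this mean is at most $2\sqrt{\tau t}+\delta$ for large $n$, uniformly in $t$ and $v$.

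Now $\lambda_{\max}(T_t+\tau t\Pi)$ is the maximum of $\lambda_{\max}(T_t+\tau t\,vv^\top)$ over unit vectors $v\in V$. The unit sphere of $V$ has a $\delta$-net of size $e^{O(m)}=e^{o(n)}$, and $V$ is independent of $T_t$. By Talagrand's inequality and a union bound,
\[ \lambda_{\max}(A)\le2\sqrt{\tau t}+5\delta \]
with overwhelming probability. Finally $1+\tau t-2\sqrt{\tau t}\ge(1-\lambda)^2=2c_0$, so $\delta=c_0/5$ gives (iv). \qed

\section{Proof of Proposition~\ref{prop:filter}}\label{app:filter}

Fix a typical history, so that $\Sigma$ is invertible and $\|\Sigma\|\le1/c_0$. By the Cauchy-Schwarz inequality, random matrices $F_1,F_2$ of the same shape satisfy
\begin{equation}\label{eq:cs}
\|\E F_1F_2^\top\|_F^2\le\E\|F_1\|_F^2\cdot\|\E F_2F_2^\top\|,\qquad\|\E F_1F_2^\top\|^2\le\|\E F_1F_1^\top\|\cdot\|\E F_2F_2^\top\| .
\end{equation}

Put $J=\mu^2\tE\circ K'$. By \eqref{eq:score}, we have $S=\Sigma^{-1}Z+\Theta$ with $\Theta=\Theta_0+\Theta_1$, where
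\begin{align*}
\Theta_0&=\mu^2(E\circ xx^\top)Z-\mu^2t\diag(d)Z-R'Z,\\
\Theta_1&=\mu^2\big((E+tI)\circ K'\big)Z-\tau tZ=\mu^2t\,Z(Z^\top Z-nI)+JZ .
\end{align*}
Lemma~\ref{lem:good} gives
\begin{equation}\label{eq:theta}
\|J\|=\tO(\sqrt{m/n}),\qquad\|\Theta\|=\tO(\sqrt m),\qquad\|\Theta\|_F=\tO(m),\qquad\|\Theta_0\|_F=\tO(\rho\sqrt m).
\end{equation}

\subsection{A first estimate}

From $\E_i[SZ^\top]=m'I$ we get
\begin{equation}\label{eq:first}
M=m'\Sigma-\Sigma\,\E_i[\Theta Z^\top].
\end{equation}
By \eqref{eq:cs} and \eqref{eq:theta}, $\|M\|\le O(m)+\tO(\sqrt m)\|M\|^{1/2}$. Hence
\begin{equation}\label{eq:crude}
\|M\|=\tO(m),\qquad\|M-m'\Sigma\|_F=\tO(m^{3/2}),
\end{equation}
where the second bound follows from the first and \eqref{eq:cs}.

Let $s\in\R^n$ be the diagonal of $\Sigma$. Since $M_{uu}=m'+\tO(\sqrt m)$ and $m\ge\sqrt n$, the second bound implies
\begin{equation}\label{eq:diag}
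\|s-\one\|=\tO(\sqrt m+\sqrt{n/m})=\tO(\sqrt m).
\end{equation}

\subsection{The conditional second moment of $\Theta_1$}

\begin{lemma}\label{lem:second}
We have $\|\E_i\Theta_1\Theta_1^\top\|=\tO(\rho^2)$.
\end{lemma}

\begin{proof}
The term $\mu^2tZ(Z^\top Z-nI)$ has second moment at most $O(m/n)\,M$ in the semidefinite order, and $(m/n)\,m=\rho^2$. It remains to treat $JZ$. Fix a unit vector $w$, which may depend on the history, and put
\[ g=Jw\in\R^n,\qquad h=Z^\top g\in\R^{m'} .\]
We must show that $\E_i\|h\|^2=\tO(\rho^2)$. Since $Z=\Sigma(S-\Theta)$,
\[ \|h\|^2=g^\top Zh=\langle\Sigma gh^\top,S\rangle-g^\top\Sigma\Theta h .\]
The last term is $\tO(\rho)\|h\|$ by \eqref{eq:theta}. We apply \eqref{eq:stein} to the first. The derivative of $g$ is
\[ \frac{\partial g_v}{\partial Z_{uj}}=\mu^2\Big(\one_{v=u}\sum_{l}\tE_{ul}w_lZ_{lj}+\tE_{vu}w_uZ_{vj}\Big). \]
Differentiating the three factors of $\Sigma gg^\top Z$ in turn gives
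\[ \operatorname{div}(\Sigma gh^\top)=\mu^2s^\top\tE(w\circ Zh)+\mu^2w^\top(\Sigma\circ\tE)Zh+\mu^2\langle\Sigma g,\,w\circ\tE d\rangle+(m'+1)\,g^\top\Sigma g .\]
We have $\|Zh\|=O(\sqrt n)\|h\|$ and $\|Zh\|_\infty=O(\sqrt m)\|h\|$. The four terms are bounded as follows.
\begin{enumerate}
\item Write $s=\one+(s-\one)$. By \eqref{eq:diag}, the first term is at most
\[ \mu^2\|\tE\one\|_\infty\|Zh\|+\mu^2\|s-\one\|\,\|\tE\|\,\|Zh\|_\infty=\tO(1+\rho)\|h\| .\]
\item The second is at most $\mu^2\|\Sigma\|_F\|Zh\|=O(\|h\|)$.
\item The third is at most $\mu^2\|\Sigma g\|\,\|\tE d\|_\infty=\tO(\rho)$.
\item The fourth is $O(m\|J\|^2)=\tO(\rho^2)$.
\end{enumerate}
Therefore $\E_i\|h\|^2\le\tO(\rho^2)+\tO(\rho)(\E_i\|h\|^2)^{1/2}$, which proves the lemma.
\end{proof}

\subsection{End of the proof}

By \eqref{eq:first}, and since $\|(m-m')\Sigma\|_F=O(\sqrt n)$, it suffices to bound $\|\E_i\Theta Z^\top\|_F$ by $\tO(m\rho)$. For $\Theta_0$, this follows from \eqref{eq:cs}, \eqref{eq:theta} and \eqref{eq:crude}. For $\Theta_1$, we substitute $Z=\Sigma(S-\Theta)$ once more:
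\[ \E_i[\Theta_1Z^\top]=\big(\E_i[\Theta_1S^\top]-\E_i[\Theta_1\Theta^\top]\big)\Sigma .\]
By \eqref{eq:cs}, \eqref{eq:theta} and Lemma~\ref{lem:second}, we have $\|\E_i\Theta_1\Theta^\top\|_F=\tO(m\rho)$.

By \eqref{eq:stein}, the $(u,v)$ entry of $\E_i[\Theta_1S^\top]$ is the conditional expectation of
\[ \sum_j\frac{\partial(\Theta_1)_{uj}}{\partial Z_{vj}}=\mu^2(m'+1)(E+tI)_{uv}K'_{uv}+\one_{u=v}\,\mu^2\Big((\tE d)_u+t\sum_ld_l-tnm'\Big). \]
The first term contributes a matrix of Frobenius norm $O(m/n)\|M\|_F\le O(m/\sqrt n)\|M\|=\tO(m\rho)$. The second contributes a diagonal matrix with entries $\tO(m/\sqrt n)$, hence of Frobenius norm $\tO(m)$. \qed

\section{Robust detection above the threshold}

We prove the converse part of Theorem~\ref{thm:graph}, with a variant of the semidefinite test of \cite{MS}. Up to taking the complement graph, $\lambda>1$. Fix $2<b<\lambda+1/\lambda$, and let
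\[ \operatorname{val}(B)=\min\{\tr D:\ D\text{ diagonal},\ D\succeq0,\ B/\sqrt n\preceq bI+D\}. \]
Changing one edge moves this value by at most $4/\sqrt n$. Under the null model the value is $0$ with high probability.

In the dense SBM, condition on types with $x^{0\top}x^0/n=I+o(1)$. By the coupling of Appendix~\ref{app:good}, $B/\sqrt n$ equals $\frac\lambda nx^0x^{0\top}+B^0/\sqrt n$ up to an error $o(1)$ in norm. Delete a fixed set of $\lceil\delta n\rceil$ vertices. The rows of $x^0$ are bounded, so by Theorem~\ref{thm:bbp} the mean of the top eigenvalue of the remaining matrix is at least $\lambda+1/\lambda-O(\delta)-o(1)$. By Talagrand's inequality, this eigenvalue is at most $b+\delta$ with probability $e^{-\Omega(n)}$, where the exponent is uniform over small $\delta$. For a small enough $\delta$, a union bound shows that with high probability it exceeds $b+\delta$ for every choice of the deleted set.

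If a feasible $D$ had $\tr D\le\delta^2n$, at most $\delta n$ of its entries would exceed $\delta$. Deleting these vertices would leave a matrix with top eigenvalue at most $b+\delta$, a contradiction. So $\operatorname{val}(B)>\delta^2n$. The test that compares $\operatorname{val}$ with $\delta^2n/2$ therefore tolerates $\delta^2n^{3/2}/10$ edge changes. \qed

\end{document}
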